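# Sorting networks with random faults: optimal depth for erasures and for errors

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a sorting network on $n$ wires, of depth $O(\log n)$, that with high probability still sorts every input after 99% of its comparators are deleted at random. The best previous depth bound was $O(\log n\log\log n)$. We determine the optimal depth and size, up to absolute constants, for every fault rate and failure probability.

If faulty comparators instead output in the wrong order, no such result is possible. At any constant fault rate, every network of depth $o(\log^2 n)$ leaves some item $n^{1-o(1)}$ positions from its place. This is tight: depth $O(\log^2 n)$ brings every item within $O(\log n)$ positions.

## 1. Introduction

Braverman, Mao and Weinberg [BMW] ask how unreliable comparisons affect the number of rounds needed for ranking. They separate *erased* comparisons from *erroneous* ones for selection, and they note how few parallel algorithms improve on repeating each comparison $\Theta(\log n)$ times. We settle the corresponding question for sorting networks, where the schedule is fixed in advance and each item is compared at most once per round.

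A *network* has wires $1,\dots,n$ and a sequence of layers of disjoint comparators. A comparator puts the smaller of its two items on one specified wire and the larger on the other. The *depth* is the number of layers, and the *size* is the number of comparators. Items cannot be copied. (The fault-tolerance literature calls such networks *circuits*.)

Each comparator fails independently with probability $p$, in one of two ways.

- A **passive fault** leaves both items where they are. This is an erased comparison.
- A **reversal fault** outputs the items in the wrong order. This is a noisy comparison.

### Previous results

Without faults the optimal depth is $\Theta(\log n)$, by Ajtai, Komlós and Szemerédi [AKS].

Yao and Yao [YY] introduced passive faults in 1985. For constant $p$, repetition gives depth $O(\log^2 n)$. Leighton, Ma and Plaxton [LMP] obtained depth $O(\log n\log\log n)$ and size $O(n\log n\log\log n)$. To my knowledge this has remained the best depth bound. Ma [Ma] later gave a fault-tolerant sorting network of size $O(n\log n)$, so for constant $p$ the novelty claimed here is the depth.

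Logarithmic depth was known in two other settings. Assaf and Upfal [AU] achieve it by copying items onto $\Theta(n\log n)$ wires. Piotrów [Pi] achieves depth $O(\log n+k)$ when there are at most $k$ passive faults in total.

With reversal faults a network cannot sort exactly with high probability. One instead minimizes the *dislocation*, the largest difference between an item's position and its rank. For small $p$, dislocation $O(\log n)$ is achievable in depth $O(\log^2 n)$ [LMP]. I know of no previous superlogarithmic depth lower bound. The $\Omega(n\log^2 n)$ size bound of Leighton and Ma [LM] concerns *destructive* faults, which can overwrite items. Adaptive algorithms sort with noisy comparisons in $O(\log n)$ rounds on $O(n)$ processors [FRPU, LMP].

### New results

**Theorem 1 (passive faults).** Let $n\ge3$, $0<p<1$ and $0<\delta\le1/2$, and put
$$d=\frac{\log n}{1-p}+\frac{\log(1/\delta)}{\log(1/p)}.$$
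There is an explicit network on $n$ wires, of depth $O(d)$, with the following property. If each comparator is deleted independently with probability $p$, then with probability at least $1-\delta$ the remaining network sorts all inputs.

Conversely, any network that sorts each fixed input with probability at least $1-\delta$ has depth $\Omega(d)$ and size $\Omega(nd)$. All implied constants are absolute.

In the notation of [BMW], comparisons survive with probability $\gamma=1-p$. For $\delta=1/\mathrm{poly}(n)$ the optimal depth is then $\Theta(\gamma^{-1}\log n)$, which is the information-theoretic bound.

**Theorem 2 (reversal faults).** Fix $0<p<1/2$, and let the input order be uniformly random.

**(a)** Consider any network of depth $T\ge1$, and put $K=(144/p)^{\lceil\sqrt T\rceil}$. For $1\le\Delta\le n/K$,
$$\Pr[\text{the output has dislocation at most }\Delta]\le \exp\!\big(-n/(K\Delta)\big).$$

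**(b)** Fix $\varepsilon>0$. Let $n$ be large, $\delta\le1/2$, and $C_p\log(n/\delta)\le\Delta\le n^{1-\varepsilon}$, where $C_p$ depends only on $p$. The least depth that achieves dislocation at most $\Delta$ with probability $1-\delta$ is
$$\Theta\big(\log n\cdot\log(n/\delta)\big).$$

By averaging, the lower bounds also hold for worst-case inputs and for randomized networks.

### Method

The network of Theorem 1 has three phases. Consider an input of zeros and ones, with $\delta=1/\mathrm{poly}(n)$.

1. An AKS-type network leaves only polylogarithmically many misplaced bits.
2. A routing network moves these bits into a polylogarithmic window around the boundary between zeros and ones.
3. A small reliable sorter cleans up that window.

Phase 1 uses the tree of bags of [AKS], in a form close to those of Paterson [Pa] and Seiferas [Se]. Analyzing AKS under faults was initiated in [LMP]. We let small parts of the network fail, and we use the fact that any one boundary is affected by only one part at each level of the tree.

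The main difficulty is that the input may be chosen after the faults. We handle this by following *tokens*, which the analysis randomly exchanges among nearby items. Expansion gives every token a drift in the right direction, except near faults. The tokens follow disjoint paths, and few disjoint paths can meet many faults.

As with AKS, the constants are enormous.

## 2. Gates and tokens

### Conventions

Logarithms are base 2. All networks we construct are *standard*: the smaller item goes to the lower-numbered wire. We may therefore pad with extra wires at the end that hold the largest items in order. Comparators touching these wires never swap. They are omitted from the actual network and treated as working in the analysis.

Comparators commute with thresholding. A zero-one vector with $z$ zeros has *radius at most* $\Delta$ if all its ones are at positions greater than $z-\Delta$ and all its zeros are at positions at most $z+\Delta$.

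Fix
$$\theta=2^{-8},\qquad \eta=1/640,\qquad R=(2/\theta)^{1/\eta}.$$
Below we choose a degree bound $D$, then a small $p_0>0$, then a large $C$. All three are absolute constants. In Sections 2–5, $L\ge C\log n$ is an integer, and the set $F$ of faulty comparators contains each comparator independently with probability $p_0$.

Call $F$ *safe* if deleting any subset of $F$ leaves a sorting network. Our main task is the following.

**Proposition 3.** There is an explicit network of depth $O(L)$ for which $F$ is safe with probability at least $1-e^{-L/2}$.

### Gates

Let $U,V$ be nonempty sets whose sizes are within a factor 40 of each other. There is an explicit bipartite graph on $(U,V)$, of maximum degree at most $D$, whose neighborhoods satisfy
$$|\Gamma(S)|\ge\min\{R|S|,\ (1-1/R)|V|\}\qquad(S\subseteq U),\tag{1}$$
and symmetrically for $S\subseteq V$.

To see this, take a constant power of a Gabber–Galil expander [GG]. For any square $M$ this gives a bounded-degree bipartite graph with sides of size $M$ that satisfies (1) with $160R$ in place of $R$. Choose $M$ between $\max(|U|,|V|)$ and four times that number. Then collapse the two sides onto $U$ and $V$, with fibers of size at most 160.

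The *gate* $(U,V)$ has one comparator for each edge, sending the larger item to $V$. By edge coloring it takes $D$ layers. A *stage* is a collection of gates on disjoint sets of wires.

A wire is *damaged* in a stage if one of its neighbors is an endpoint of a faulty comparator of that stage. If $u\in U$ is undamaged, then during the gate its value only decreases and the values of its neighbors only increase. Hence:

> $(*)$ After the gate, every neighbor of an undamaged $u\in U$ holds a value at least as large as that on $u$. The symmetric statement holds for $V$.

This is true whether or not the faulty comparators swap.

### Few disjoint paths meet many faults

A *track* through $\ell$ consecutive stages is a sequence of wires $u_0,\dots,u_\ell$ such that $u_{j-1}$ and $u_j$ are within distance $D+2$ in the graph of the $j$th stage. It is *bad* if $u_j$ is damaged in that stage for at least $\eta\ell$ indices $j\ge1$. Tracks are *disjoint* if they occupy different wires at each time.

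Let $A$ be a set of wires and $\tau$ a time between stages. Say that $F$ is *sparse for* $(A,\tau,\ell)$ if every family of disjoint bad tracks of length $\ell$, starting in $A$ at time $\tau$, has at most $\theta^\ell|A|+L/\ell$ members.

**Lemma 4.** For each fixed triple, $F$ is sparse with probability at least $1-e^{-L}$.

*Proof.* Put $k=\lfloor\theta^\ell|A|+L/\ell\rfloor+1$ and $\Lambda=(D+1)^{D+2}$. There are at most $|A|\Lambda^\ell$ tracks, so the number of families of $k$ tracks is at most
$$(e|A|\Lambda^\ell/k)^k\le(e\Lambda/\theta)^{k\ell}.$$

A disjoint family visits $k\ell$ distinct wire-stage pairs. At most $D^2k\ell$ comparators can damage these pairs, and each comparator damages at most $2D$ of them. So all $k$ tracks are bad with probability at most
$$2^{D^2k\ell}\,p_0^{\eta k\ell/(2D)}.$$
For small enough $p_0$, the product of the two bounds is at most $e^{-k\ell}\le e^{-L}$. ∎

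### Steering tokens

Fix $F$, the input, and the behavior of the faulty comparators, so that the run is deterministic. For the analysis we place tokens on some wires, at most one per wire. During a stage, tokens travel with the items. Between stages, tokens may be created or deleted.

Suppose that in a gate $(U,V)$ all items above some threshold carry tokens, and that there are fewer than $|V|/2$ such items. We may then *steer* their tokens toward $V$, as follows.

After the gate, let $S$ be the set of undamaged wires of $U$ that hold such items. By $(*)$, every wire of $\Gamma(S)$ also holds one, so $|\Gamma(S)|<|V|/2$. By (1), $|\Gamma(S')|\ge R|S'|$ for every $S'\subseteq S$. Hall's theorem gives disjoint stars, one centered at each wire of $S$, each with $R$ leaves in $V$. **Permute the tokens of each star uniformly at random.** The items do not move.

A steered token that finishes in $U$ has a *mishap*. If it finishes on an undamaged wire of $U$, it also has a *slip*. Given the past, a token slips in a stage with probability at most $1/R$.

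Tokens on items below a threshold can be steered toward $U$ in the same way. Each token will be steered at most once per stage, so the tokens follow disjoint tracks.

**Lemma 5.** Suppose $F$ is sparse for $(A,\tau,\ell)$. Among the tokens in $A$ at time $\tau$, the expected number that survive the next $\ell$ stages and have at least $2\eta\ell$ mishaps in them is at most
$$2\theta^\ell|A|+L/\ell.$$

*Proof.* Such a token either follows a bad track or slips at least $\eta\ell$ times. At most $\theta^\ell|A|+L/\ell$ tokens do the first. Each token does the second with probability at most $2^\ell R^{-\eta\ell}=\theta^\ell$. ∎

Steering never changes the set of occupied wires. Bounds on expected numbers of tokens therefore give deterministic conclusions about the run.

## 3. Phase 1: few items cross any boundary

**Proposition 6.** There are a network of depth $O(\log n)$ and a list of $O(nL^2)$ triples with the following property. Suppose $F$ is sparse for all these triples. Then for every input permutation of $[n]$ and every $z$, at most $L^3$ of the first $z$ output wires hold items larger than $z$. This holds even if each faulty comparator arbitrarily swaps or does not swap.

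### Construction

Pad to $N<4n$ wires, where $N$ is a power of 4. Let $b$ be the power of 4 in $[L^2,4L^2)$. If $N\le b$, the empty network works. Otherwise put $h=\log(N/b)$. This number is even, and $h\le L/32$ if $C$ is large.

Take a complete binary tree of height $h$. Associate with the nodes at depth $i$, from left to right, the consecutive intervals of $n_i=N/2^i$ items. The items in a node's interval are its *natives*. All other items are its *outsiders*.

At each time $t=0,\dots,4h$, the wires are partitioned into *bags*, one per node. The partition does not depend on the input. A node at depth $i$ is *active* when $i\equiv t\pmod2$, and inactive nodes have empty bags. For $i\equiv t\pmod 2$ define
$$c(i,t)=b\,2^{3i+h-t},\qquad
g(i,t)=\begin{cases}0&\text{if }i\le1\text{ or }c(i,t)\le4b,\\ \min\{n_i,c(i,t)\}&\text{otherwise.}\end{cases}$$
The ratio $c(i,t)/b$ is an integer power of 4. We maintain the following rule:
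$$\text{the subtree of an active node at depth $i$ contains $n_i-g(i,t)$ wires.}\tag{2}$$
For $i>h$ this expression is zero throughout, as it should be. At time 0 all wires are at the root, which agrees with (2).

By (2), an active bag at depth $i$ has size
$$m=4g(i+2,t)-g(i,t)\le256\,c(i,t).\tag{3}$$
In *round* $t$, which leads from time $t$ to time $t+1$, the node sends $a$ wires to its parent and $s$ wires to each child, where
$$a=2g(i+1,t+1)-g(i,t),\qquad s=2g(i+2,t)-g(i+1,t+1).$$
Then $a+2s=m$. Rule (2) is preserved because
$$2\big(n_{i+2}-g(i+2,t)\big)+s=n_{i+1}-g(i+1,t+1).$$

Write $c=c(i,t)$, so that $c(i+1,t+1)=4c$ and $c(i+2,t)=64c$. There are three types of active node.

| Type | Condition | $a$ | $s$ |
|---|---|---|---|
| closed | $i=0$ or $c\le b$ | $0$ | $m/2$ |
| returning | not closed, $n_{i+1}\le 4c$ | $m$ | $0$ |
| regular | not closed, $n_{i+1}\ge 8c$ | $7c$ or $8c$ | between $4c$ and $124c$ |

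A round has two stages. Order the bag's wires by index and cut them into consecutive parts $B_1,B_2,B_3,B_4$ of sizes $a/2,s,s,a/2$.

1. A regular node, or a closed node with a nonempty bag, applies the gate $(B_1\cup B_2,\ B_3\cup B_4)$.
2. A regular node then applies the gates $(B_1,B_2)$ and $(B_3,B_4)$.

Every active node then sends $B_1\cup B_4$ to its parent, $B_2$ to its left child, and $B_3$ to its right child.

All gates are standard, and their sides have sizes within a factor 40. There are $8h$ stages. We require sparsity for each bag, starting at the time of that bag, for every length up to the end of the phase. This gives $O(Nh^2)=O(nL^2)$ triples.

### An ideal run

Fix a real run. Regard each faulty comparator as the fixed operation, swap or identity, that it performed in this run. We compare the real run with an *ideal run*, which uses the same input and operations but also makes *repairs*.

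Nodes at depth $i\ge1$ become closed at time $t_i=3i+h$. At that time, before the next round, consider each pair of siblings at depth $i$. The repair exchanges, in pairs, the outsiders in one sibling's subtree with the outsiders in the other's. The last repairs take place at the final time $t_h=4h$.

We check by induction on $i$ that this is possible and that, from then on, each sibling's subtree holds exactly its natives. The two subtrees together hold exactly the natives of their parent. Each has $n_i$ wires, so they have equally many outsiders, and the repair removes them all. Afterwards each sibling sends nothing up, and by (2) it receives nothing from above.

An outsider of a node is an outsider of all its descendants. Thus, for every node $v$, a repair can only shrink the set of wires in $v$'s subtree that hold outsiders of $v$.

Let $X(v,t)$ be the number of such wires in the ideal run at time $t$, before any repair at that time.

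**Lemma 7.** If $v$ is active at time $t$ and has depth $i$, then $X(v,t)\le c(i,t)$.

*Proof.* The claim is trivial at time 0 and for the root. Assume it through time $t$. Let $v$ be active at time $t$, at depth $i$, and put $c=c(i,t)$. We must show that $X(w,t+1)\le4c$ for each child $w$ of $v$.

If $t+1>t_{i+1}$, then $X(w,t+1)=0$. So assume $t+1\le t_{i+1}$, which gives $c\ge b/4\ge L^2/4$.

**Step 1: each child $w$ satisfies $X(w,t)\le c/2$.**

Up to time $t$, keep a token on every wire in $w$'s subtree that holds an outsider of $w$. A token is created when such a wire arrives from $v$. It is deleted when its wire is sent to $v$, or when a repair puts a native of $w$ on its wire.

No node in $w$'s subtree is closed before time $t$. A returning node sends all its tokens up. Now consider a regular node in this subtree, and let $c'$ be its current value of $c(\cdot,\cdot)$. Its tokens lie on its own outsiders, so by induction it has at most $c'$ of them. Every side of each of its gates has at least $3.5c'$ wires.

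We may therefore steer the tokens on items above $w$'s interval first toward $B_3\cup B_4$ and then toward $B_4$. Likewise, we steer those on items below the interval toward $B_1\cup B_2$ and then toward $B_1$. A token with no mishap in a round is sent up.

A token that was created at time $t-\ell$ and is alive at time $t$ has moved down at least as often as up. It has therefore had at least $\ell/2$ mishaps in $2\ell$ stages. It started in $w$'s bag, which by (3) had at most $256\,c(i+1,t-\ell)=2^{11+\ell}c$ wires. No tokens are created at time $t$, since $w$ is inactive. Lemma 5 gives
$$X(w,t)\le\sum_{\ell=1}^{4h}\Big(2\theta^{2\ell}\,2^{11+\ell}c+\frac L{2\ell}\Big)\le\frac c4+2hL\le\frac c2.$$

**Step 2: at most $7c/2$ outsiders of $w$ arrive in round $t$.**

We may assume that $s>0$ and, by symmetry, that $w$ is the right child. Let $w'$ be its sibling. Let $x_-$ and $x_+$ count the items in $v$'s bag that lie below and above $v$'s interval. By induction, $x_-+x_+\le c$.

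The subtree of $w'$ has $n_{i+1}-2g(i+2,t)$ wires. By Step 1, the number of natives of $w'$ in $v$'s bag is at most
$$2g(i+2,t)+X(w',t)=\frac{m+g(i,t)}2+X(w',t)\le\frac m2+c.$$
Call an item *low* if it is below $w$'s interval. The bag contains at most $m/2+c+x_-$ low items.

After the first stage, let $S$ be the set of undamaged wires of $B_3\cup B_4$ that hold low items. By $(*)$,
$$|S|+|\Gamma(S)|\le m/2+c+x_-.$$
By (1), either $R|S|\le|\Gamma(S)|\le m/2$, or $|\Gamma(S)|\ge(1-1/R)m/2$. In both cases
$$|S|\le c+x_-+\frac m{2R}\le\frac{5c}4+x_-.$$

Sparsity, applied to stationary tracks of length 1, shows that at most $\theta m+L\le5c/4$ wires of the bag are damaged in this stage. Hence $B_3\cup B_4$ holds at most
$$\frac{5c}4+x_-+\frac{5c}4+x_+\le\frac{7c}2$$
outsiders of $w$. The second stage does not change this count.

Adding the two steps gives $X(w,t+1)\le4c$. ∎

### Proof of Proposition 6

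Fix $z$. Replace items larger than $z$ by ones and the other items by zeros.

A repair between two siblings changes this zero-one vector only if their parent's interval contains both $z$ and $z+1$. At most one parent at each depth has this property. By Lemma 7, that repair changes at most $2c(i,t_i)=2b$ entries.

Comparators, swaps and identities do not increase Hamming distance. So the real and ideal outputs differ in at most $2bh$ entries.

In the ideal output, each leaf holds exactly its $b$ natives. Hence any two ideal runs have zero-one outputs that differ in at most $b$ entries.

Finally, the network is standard, so the sorted input, with all comparators behaving correctly, produces the sorted output. By the triangle inequality, every real output is within distance $4bh+b\le L^3$ of the sorted vector. ∎

## 4. Phase 2: gathering the misplaced bits

In this section and the next, items are bits. Each comparator in $F$ either works or does nothing. Equal bits are never exchanged.

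**Proposition 8.** There is a network of $80L$ stages with the following property. Suppose $F$ is sparse for $([n],0,80L)$, with time measured from the start of this network. Then every input that has $z$ zeros, and at most $L^3$ ones among its first $z$ entries, is mapped to a vector of radius at most $18L^4$.

### Construction

Take a complete binary tree of height $\lceil\log n\rceil$ and hang a path of $L$ new nodes from each leaf, as in the noisy binary search of [FRPU]. The resulting tree has height at most $2L$.

Write this tree as a string of balanced parentheses, with one matching pair per node. Give each position in the string a *block* of $\beta=3L^3$ consecutive wires, padding as needed.

A *jump stage* applies a gate from each opening block to its matching closing block. An *odd* or *even step stage* applies a gate from block $i$ to block $i+1$ for each odd or even $i$, respectively. A *period* consists of four stages:
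$$\text{jump, odd step, jump, even step.}$$
The network consists of $20L$ periods.

### Proof of Proposition 8

We show that every one finishes at a position greater than $z-18L^4$. The argument for zeros is the mirror image, since the number of zeros after position $z$ is also at most $L^3$.

Let $k$ be the last closing parenthesis of a leaf whose block lies within the first $z$ wires. If there is none, then $z<(2L+2)\beta$ and there is nothing to prove. Otherwise, the bound on the height gives
$$z<(k+4L+2)\beta.\tag{4}$$

**A distance function.** From a position $i<k$, the *greedy move* jumps to the matching parenthesis if $i$ is an opening whose match is at most $k$. Otherwise it steps to $i+1$. Let $f(i)$ be the number of greedy moves from $i$ to $k$. We need three facts.

1. *We have $f(i)\le17L$.* The greedy route visits the inside of a pair only if that pair encloses $i$ or $k$. There are at most $4L$ such pairs, and each has at most four parentheses immediately inside it. So the route visits at most $16L+2$ positions.

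2. *Within $[1,k]$, a jump in either direction changes $f$ by 1, and a step in either direction changes it by at most 3.* The only non-greedy forward move is a step into a pair that could have been jumped. If its node has $q\le2$ children, this step changes $f$ by $2q-1$.

3. *If $f(i)\le L$, then $i\ge k-L-1$.* The hanging path containing $k$, together with its top node, is written as $L+1$ openings followed by $L+1$ closings. Position $k$ is the first of these closings. Each jump or step moves at most one node along this path, so leaving the substring takes more than $L$ moves.

**Tokens.** Put a token on each one in the first $k$ blocks, and delete it if it leaves those blocks. No new ones enter these blocks, so there are always at most $L^3<\beta/2$ tokens. In every gate that lies within the first $k$ blocks, steer the tokens toward the later block.

Consider a token that survives to the end and has $\mu\le L/4$ mishaps. Group the stages into pairs, each a jump stage followed by a step stage.

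In a pair without a mishap, the token makes only greedy moves, because it takes any available greedy jump before it can step. In a whole period without a mishap, it makes at least one greedy move unless it is already in block $k$. In a pair with a mishap, $f$ increases by at most 4.

If the token were never in block $k$ at the start of a period, its final value of $f$ would be at most
$$17L+4\mu-(20L-\mu)<0.$$
So it is in block $k$ at the start of some period, and it finishes with $f\le4\mu\le L$.

Thus a token that finishes with $f>L$ has more than $L/4=2\eta\cdot80L$ mishaps. By Lemma 5, the expected number of such tokens is at most
$$2\theta^{80L}n+1/80<1.$$
The number of tokens that finish with $f>L$ is deterministic, so it is zero.

By fact 3 and (4), every one finishes at a position greater than
$$(k-L-2)\beta>z-(5L+4)\beta\ge z-18L^4.\qquad∎$$

## 5. Phase 3 and the proof of Theorem 1

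*Odd-even transposition* alternates between comparing all adjacent pairs $(j,j+1)$ with $j$ odd and comparing all those with $j$ even.

**Lemma 9.** For $4L$ layers of odd-even transposition on $m\le\sqrt L$ wires, $F$ is safe with probability at least $1-e^{-L}$.

*Proof.* First delete all of $F$, and fix a zero-one input. It has fewer than $L$ inversions, and every swap removes one.

If the vector is unsorted at the start of a double layer, some adjacent pair is inverted. If that pair's comparator works, at least one swap occurs in the double layer. So the vector remains unsorted after $2L$ double layers with probability at most $2^{2L}p_0^L$. A union bound over the inputs gives $(8p_0)^L\le e^{-L}$.

It remains to check that restoring comparators cannot hurt. Let $y_j$ be the number of ones on the first $j$ wires. A working comparator $(j,j+1)$ replaces $y_j$ by $\max(y_{j-1},y_{j+1}-1)$. This operation is monotone in $y$ and never increases $y$. The sorted vector has the smallest possible $y$, so it is still reached. ∎

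An *$m$-sorter* sorts a set of at most $m$ wires into index order. If a vector is sorted outside an interval of length $W$, then two rounds of $2W$-sorters finish sorting it. Use consecutive windows of length $2W$, shifted by $W$ in the second round. Sorting a window does not enlarge the unsorted interval, and some window contains that interval.

The next lemma is a version of Leighton's columnsort [Le].

**Lemma 10.** A constant number of rounds of disjoint $\lfloor\sqrt L\rfloor$-sorters can sort $L^5$ wires.

*Proof.* On $s^3$ wires, first sort the $s$ consecutive chunks of length $s^2$. The numbers of zeros in the residue classes modulo $s$ now differ by at most $s$. Next sort each residue class. The vector is then sorted outside an interval of length $s^2$, and two rounds of $2s^2$-sorters finish.

For large $m$, four rounds of $m$-sorters therefore sort $\lfloor\sqrt{m/2}\rfloor^3\ge m^{4/3}$ wires. Apply this construction recursively nine times. ∎

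### Proof of Proposition 3

Run Phases 1 and 2, followed by two rounds of $72L^4$-sorters on shifted windows. Implement these sorters using Lemmas 9 and 10. The total depth is $O(L)$.

We need $O(nL^2)$ sparsity conditions and the safety of $O(n)$ small sorters. All of these hold except with probability $O(nL^2)e^{-L}\le e^{-L/2}$.

Suppose they hold, and delete any subset of $F$. By Propositions 6 and 8, every zero-one input has radius at most $18L^4$ after Phase 2. Phase 3 then sorts it. By the zero-one principle, $F$ is safe. ∎

### Proof of Theorem 1

**Upper bound for $p>p_0$.** Apply Proposition 3 with $L=\Theta(\log(n/\delta))$, and repeat each layer $\lceil\log p_0/\log p\rceil$ times. All copies of a given comparator fail with probability at most $p_0$. The depth is $O(\log(n/\delta)/\log(1/p))$. This is $O(d)$ because $\ln(1/p)\ge1-p$.

**Upper bound for $p\le p_0$.** Put $k=\lfloor\log p/\log p_0\rfloor$. The fault set can be coupled to lie in the intersection of $k$ independent $p_0$-random sets. It is safe if any one of those sets is safe. The failure probability is therefore at most $e^{-kL/2}$, and $L=O(\log n+k^{-1}\log(1/\delta))=O(d)$ suffices.

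**Lower bound.** Suppose a network of size $S$ sorts each fixed input with probability at least $1-\delta$.

If a wire meets $j$ comparators, they all fail with probability $p^j$. Choosing an input with the wrong item on this wire shows that $p^j\le\delta$. Hence
$$S\ge\frac n2\cdot\frac{\log(1/\delta)}{\log(1/p)}.$$

If $W$ comparators survive, at most $2^W$ input permutations are sorted. For a uniformly random input this gives
$$\tfrac12\le\Pr[W\ge\log n!-2]+\tfrac14.$$
Therefore $(1-p)S=\mathbb E W\ge(\log n!-2)/4$.

Together the two bounds give $S=\Omega(nd)$. The depth is at least $2S/n$. ∎

**Two further consequences.** An unsafe set of $k$ comparators would make $F$ unsafe with probability at least $p_0^k$. So Proposition 3 also recovers Piotrów's depth $O(\log n+k)$ for $k$ worst-case faults.

Proposition 6 applies to reversal faults of rate at most $p_0$. In depth $O(\log n)$, it solves the Partition problem of [BMW] for all cutoffs at once, with $O(\log^3n)$ mistakes per cutoff. Summing over the cutoffs, the *average* item ends within $O(\log^3 n)$ of its place. We next show that the worst item must still end very far away.

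## 6. The lower bound for reversal faults

In this section comparators may have either orientation. We represent the noise as follows. Independently, each comparator

- is forced to swap, with probability $p$;
- is forced not to swap, with probability $p$;
- works correctly, with probability $1-2p$.

Whatever its inputs, it then errs with probability exactly $p$.

Identify items with their ranks, and let $Z\subseteq[n]$. Call a configuration *$(Z,r)$-tame* if, whenever item $x$ is on wire $u$ and $|x-u|>r$, both $x$ and $u$ are within distance $r$ of $Z$. Thus $(\varnothing,r)$-tame means dislocation at most $r$.

The key lemma says that, away from a small exceptional set, a whole sequence of layers can reduce dislocation by at most a factor of 3.

**Lemma 11.** Consider at most $s$ consecutive layers. Suppose the configuration after them is $(Z,r)$-tame with probability at least $\sigma>0$. Then there is a deterministic set $Z'\supseteq Z$ with
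$$|Z'|\le|Z|+(8/p)^s\ln(1/\sigma)$$
such that, whenever the configuration after these layers is $(Z,r)$-tame, the configuration before them is $(Z',3r)$-tame. If $\sigma>1-p^s$, we may take $Z'=Z$.

*Proof.* Let $Q(u)$ be the set of wires on which an item starting at $u$ can finish. Then $u\in Q(u)$ and $|Q(u)|\le2^s$. Each wire belongs to at most $2^s$ of these sets.

Call $u$ *dangerous* if there are $v,v'\in Q(u)$ with
$$\operatorname{dist}(v,Z)>2r\quad\text{and}\quad|v-v'|>2r.$$

Whatever item $x$ starts on a dangerous wire, some route for it violates tameness. If $|x-v|>r$, route it to $v$. Otherwise $\operatorname{dist}(x,Z)>r$ and $|x-v'|>r$, so route it to $v'$. The noise forces the chosen route with probability at least $p^s$.

Suppose there are $M$ dangerous wires. We can greedily choose at least $M/4^s$ of them whose sets $Q(u)$ are pairwise disjoint. Their routes share no comparator. Given the starting configuration, the events that force these routes are therefore independent. Hence
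$$\sigma\le(1-p^s)^{M/4^s},\qquad\text{so}\qquad M\le(4/p)^s\ln(1/\sigma).$$
A single dangerous wire already gives $\sigma\le1-p^s$. Let $Z'$ be the union of $Z$ and the sets $Q(u)$ of all dangerous wires.

Now suppose the final configuration is $(Z,r)$-tame. Let item $x$ start on $u$ and finish on $v$, with $|x-u|>3r$. We show that $u$ and $x$ are within $3r$ of $Z'$.

- Suppose $|u-v|\le2r$. Then $|x-v|>r$, so $x$ and $v$ are within $r$ of $Z$. Thus $u$ is within $3r$ of $Z$.
- Suppose $|u-v|>2r$. If $u$ is dangerous, then $u,v\in Z'$. If not, both are within $2r$ of $Z$, because both belong to $Q(u)$. By tameness, $x$ is within $r$ of $v$ or of $Z$, so it is within $3r$ of $Z'$. ∎

### Proof of Theorem 2(a)

Suppose the success probability is $\sigma>\exp(-n/(K\Delta))$. Put $s=\lceil\sqrt T\rceil$, and divide the network into $s$ groups of at most $s$ layers each.

Apply Lemma 11 to the groups in reverse order, starting from $(\varnothing,\Delta)$. Each tameness event contains the success event, so each has probability at least $\sigma$. We conclude that success implies that the input is $(Z,r)$-tame, for a fixed set $Z$, where
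$$r=3^s\Delta,\qquad |Z|\le s(8/p)^s\ln(1/\sigma).$$

The number of wires within distance $r$ of $Z$ is at most
$$3r|Z|\le\tfrac12K\Delta\ln(1/\sigma)<n/2.$$
Every other wire must initially hold an item within $r$ of its index. For a uniformly random input, this has probability at most
$$(6r/n)^{n/2}\le(6\cdot3^s/K)^{n/2}\le4^{-n}.$$
This contradicts the assumed value of $\sigma$. ∎

### Lower bound in Theorem 2(b)

If $K\le n/\Delta$, part (a) bounds the success probability by $1/e$. So $K>n/\Delta\ge n^\varepsilon$, which gives $T=\Omega(\log^2n)$. This suffices when $\delta\ge p^2$.

If $\delta<p^2$, let $s$ be the largest integer with $p^s>\delta$. Then $s=\Theta(\log(1/\delta))$. Apply the last assertion of Lemma 11 to $J=\lceil T/s\rceil$ groups of layers. It shows that the input has dislocation at most $3^J\Delta$ with probability at least $1/2$.

Considering the item on wire 1 gives $3^J\Delta+1\ge n/2$. Hence $J=\Omega(\log n)$ and $T=\Omega(\log n\log(1/\delta))$. The two bounds together give $T=\Omega(\log n\log(n/\delta))$. ∎

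## 7. The matching upper bound for every $p<1/2$

Constants in this section depend on $p$. Put $\rho=(1-p)/p>1$. The next proof uses the exponential transform familiar from the asymmetric exclusion process [Gä].

**Lemma 12.** Run at least $C'm$ layers of odd-even transposition, with reversal faults, on $m$ bits of which $\kappa$ are ones. If $C'$ is large enough, then for every integer $a\ge0$,
$$\Pr[\text{some one finishes outside the last }\kappa+a\text{ wires}]\le\frac{2\rho^{-a}}{\rho-1}.$$
The symmetric statement holds for zeros.

*Proof.* Let $y_j$ count the ones on the first $j$ wires. When the comparator $(j,j+1)$ acts, the new value $y_j'$ satisfies
$$\mathbb E[\rho^{y_j'}\mid y]=(1-p)\rho^{y_{j-1}}+p\rho^{y_{j+1}}.$$
This is checked directly in the three cases $y_{j+1}-y_{j-1}=0,1,2$.

Unroll this identity backward in time. The final value of $\mathbb E\rho^{y_j}$ equals the expected initial value of $\rho^{y_S}$, where $S$ is the endpoint of a random walk started at $j$. The walk moves left with probability $1-p$, is stopped at $0$ and $m$, and otherwise takes at least $C'm-1$ steps.

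By gambler's ruin, the walk stops at $m$ with probability at most $\rho^{j-m}$. By Hoeffding's inequality, it has not stopped with probability at most $\rho^{-m}$. Since $y_0=0$ and $y_S\le\kappa$,
$$\mathbb E[\rho^{y_j}-1]\le2\rho^{\kappa+j-m}.$$
Apply Markov's inequality with $j=m-\kappa-a$. If this number is not positive, there is nothing to prove. ∎

Now let $L=\lceil C''\log(n/\delta)\rceil$ with $C''$ large, and let $\xi=1/100$.

**Processing a window.** Let $w\ge L$, and consider a window of at most $w$ consecutive wires. Assign each wire independently and uniformly to one of $q=\lfloor w/L\rfloor$ columns. On each column, in index order, run $\lceil3C'L\rceil$ layers of odd-even transposition.

Since $L\le w/q\le2L$, Chernoff bounds apply to any fixed set $A$ of wires in the window. Each column contains $(|A|\pm\xi w)/q$ wires of $A$, except with probability $e^{-\Omega(L)}$ per column.

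Suppose the window has $\kappa$ ones. Apply this estimate to the whole window, to the positions of the ones, and to the last $\kappa+\lceil3\xi w\rceil$ wires. (If the window has fewer wires than that, the conclusion below is trivial.) Each column then has at most $3L$ wires. By Lemma 12, its ones finish within its last $(\kappa+2\xi w)/q$ wires, except with probability $e^{-\Omega(L)}$.

Hence, except with probability $qe^{-\Omega(L)}$, all ones finish within the last
$$\kappa+\lceil3\xi w\rceil\le\kappa+w/32$$
wires of the window. The symmetric statement holds for zeros.

**Halving the radius.** Suppose a zero-one vector has radius at most $r$, where $r\ge L$ is a power of 2. Process consecutive windows of length $w=8r$ in parallel. Then repeat with the windows shifted by $4r$, using fresh randomness.

By the preceding estimate, each pass increases the radius by at most $r/4$. In at least one of the two passes, the unsorted interval lies within a single window, and that pass reduces the radius to at most $r/4$. So the two passes leave radius at most $r/2$.

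Start with $n\le r<2n$ and halve until $r<L$. This uses depth $O(L\log n)$. Reversal comparators commute with thresholding, so we may take a union bound over thresholds, passes and columns. For each fixed input, the failure probability is at most $\mathrm{poly}(n)e^{-\Omega(L)}\le\delta$.

If every threshold vector has radius at most $L$, the dislocation is at most $L\le\Delta$. Finally, averaging over the column assignments gives a fixed network with the same guarantee for a uniformly random input. This completes the proof of Theorem 2. ∎
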